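# Finite-time blow-up of Hölder solutions to the 2D Boussinesq system: the whole supercritical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the unforced Boussinesq system on $\mathbb R^2$ with viscosity $\Lambda^{2\alpha}$ and no thermal diffusion. For $0<\alpha<\frac12$ it is locally well-posed for temperatures in $C^{1-2\alpha+\kappa}$ and velocities in $C^{1,\kappa}$. We prove that, for every such $\alpha$ and some $\kappa=\kappa(\alpha)>0$, solutions in this subcritical class can blow up in finite time. The result holds for every Prandtl number, including $\mathrm{Pr}=\infty$, which is the fractional Stokes-transport system. The initial temperature is compactly supported, and for finite $\mathrm{Pr}$ the fluid starts from rest. At the singular time the temperature leaves the supercritical space $C^{1-2\alpha-\kappa}$. Hence the exponent $\alpha=\frac12$ in the global regularity theorems of Hmidi–Keraani–Rousset and of Cobb is sharp in Hölder spaces.

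## 1. Introduction

### 1.1. The problem and the main objective

Let $\Lambda=(-\Delta)^{1/2}$ and $\varepsilon=1/\mathrm{Pr}\in[0,\infty)$. This paper concerns the system
$$
\partial_t\theta+u\cdot\nabla\theta=0,\qquad
\varepsilon(\partial_tu+u\cdot\nabla u)+\Lambda^{2\alpha}u+\nabla\Pi=\theta e_2,\qquad
\operatorname{div}u=0 \tag{B$_\alpha$}
$$
on $\mathbb R^2$. For $\varepsilon=0$ no initial velocity is prescribed, and
$$u=\mathcal S\theta:=\nabla^\perp\Lambda^{-2-2\alpha}\partial_1\theta,\qquad \nabla^\perp=(\partial_2,-\partial_1).$$
This is the fractional Stokes-transport system. We work throughout in the supercritical range
$$0<\alpha<\tfrac12,\qquad \gamma:=1-2\alpha .$$
The velocity is $2\alpha$ derivatives smoother than the temperature. So $C^\gamma$ is the critical space for $\theta$, and the conserved $L^\infty$ norm lies below it. Our objective is to decide whether regularity above $C^\gamma$ can be lost in finite time.

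### 1.2. Global regularity and its failure

Global regularity for $\alpha=1$ is due to Chae [4] and Hou–Li [16]. Hmidi, Keraani and Rousset [15] reached $\alpha=\frac12$. Cobb [6] treated $\varepsilon=0$ for $\alpha\ge\frac12$. For $\alpha>\frac12$, Khor–Xu [17] and Lazar–Xue–Yang [19] proved global well-posedness for bounded temperatures and persistence of regular patches. The estimates of [19] are uniform in $\mathrm{Pr}$ and rest on a gain of $2\alpha-1$ derivatives. For systems with both viscosity and diffusion, see [21], where the supercritical regime is described as largely out of reach.

Singularities are known in neighbouring problems.

- **Inviscid Boussinesq.** After Elgindi's work on the Euler equations [13], Chen–Hou [5] and Elgindi–Pasqualotto [14] obtained blow-up in Hölder classes. Alpöge–Buckmaster [1] obtained it with a smooth force.
- **Hypodissipative Navier–Stokes.** Córdoba, Martínez-Zoroa and Zheng [9] obtained blow-up in three dimensions, with a force and dissipation of small order.
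- **Porous media.** For the incompressible porous media equation, which is the case $\alpha=\varepsilon=0$, unforced blow-up was proved by Zheng [23] and Dai [10].

For $\alpha=1$, Kiselev–Park–Yao [18] proved growth in infinite time.

We work in the following class.

**Proposition 1.1.** *Let $0<\kappa<2\alpha$ and $\varepsilon\ge0$. Let $\theta_0\in C^{\gamma+\kappa}$ have compact support and, if $\varepsilon>0$, let $u_0\in L^2\cap C^{1,\kappa}$ be divergence-free. Then for some $T>0$ the system* (B$_\alpha$) *has a solution with*
$$\theta\in L^\infty(0,T;C^{\gamma+\kappa}),\qquad u\in L^\infty(0,T;L^2\cap C^{1,\kappa}). \tag{1.1}$$
*Solutions in this class are unique.*

For $\varepsilon=0$ this is essentially contained in [6]. Our main result is that these solutions need not be global.

**Theorem 1.2.** *For every $\alpha\in(0,\frac12)$ there is $\kappa>0$ with the following property. For every $\varepsilon\ge0$ there is a compactly supported $\theta_0\in C^{\gamma+\kappa}(\mathbb R^2)$ such that the solution of* (B$_\alpha$)*, with $u_0=0$ if $\varepsilon>0$, satisfies (1.1) for all $T<1$, while*
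$$\lim_{t\to1}\|\theta(t)\|_{C^{\gamma-\kappa}}=\infty,\qquad \int_0^1\|\operatorname{curl}u(t)\|_{L^\infty}\,dt=\infty .$$

The pair $(m\theta(mt),mu(mt))$ solves the system with $\varepsilon/m$ in place of $\varepsilon$. So blow-up also occurs, at a later time, for data of arbitrarily small $C^{\gamma+\kappa}$ norm.

As in [13], the exponent $\kappa$ is small. We do not obtain blow-up from $C^\infty$ data.

### 1.3. Regularization at infinite Prandtl number

The Stokes-transport system is invariant under $(t,\theta)\mapsto(-t,-\theta)$. We therefore construct a singular datum that becomes regular. To reach finite $\mathrm{Pr}$, we allow an extra drift.

A scalar is called *symmetric* if it is even in $x_1$ and odd in $x_2$. A vector field is *symmetric* if it equals $\nabla^\perp\psi$ with $\psi$ odd in both variables. Put $\kappa_1=\frac14\min\{\alpha,\gamma\}$.

**Theorem 1.3.** *There is $\kappa\in(0,\kappa_1)$, depending only on $\alpha$, such that for every $d>0$ there are symmetric functions $\rho_n^*\in C_c^\infty(B_1\setminus\{0\})$, $n\ge0$, with the following properties.*

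1. *The series $\rho^*=\sum\rho_n^*$ converges uniformly, and $\rho^*\notin C^{\gamma-\kappa}$.*
2. *Let $N\ge0$, and let $w$ be symmetric with $\int_0^1\|w\|_{C^{1,\alpha}}dt\le1$. Then the solution of*
$$\partial_t\rho+(\mathcal S\rho+w)\cdot\nabla\rho=0,\qquad \rho(0)=\sum_{n\le N}\rho_n^* \tag{1.2}$$
*exists on $[0,1]$, is supported in $B_1$, and satisfies*
$$\|\nabla\rho(t)\|_\infty\le C_N,\qquad \|\rho(t)\|_{C^{\gamma-\kappa_1}}\le d,\qquad \sup_{t_0\le t\le1}\|\rho(t)\|_{C^{\gamma+\kappa}}\le C(t_0)\quad(t_0>0).$$
*The constants are independent of $w$, and $C(t_0)$ is independent of $N$.*

### 1.4. Main ideas of the proof and organization

Each $\rho_n^*$ is a stably stratified layer whose level curves are pinched near the origin. The pinch is gentle but extends over many horizontal scales. As it relaxes, it expands the fluid near the origin vertically by a large factor.

Suppose that the outer layers provide a total expansion $\lambda$. This divides the $C^\gamma$ norm of a much smaller flat layer by $\lambda^\gamma$. The small layer may therefore start with a norm close to $\lambda^\gamma$. It then relaxes quickly and contributes an expansion $\lambda^{c_0}$ of its own. So $\lambda_{n+1}=\lambda_n^{1+c_0}$. Our stability estimates lose only powers of $\lambda_n$, which allows the $n$-th layer to have size $\lambda_n^{-B}$ with $B$ fixed. This is why the Hölder exponent changes by a fixed amount.

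The main difficulty is that the same flow compresses horizontal variations by $\lambda$, and so amplifies them. They must be damped first. The damping has negative order and degenerates at high vertical frequency. In Section 3 we obtain a uniform decay rate by a vector field method in which some horizontal derivatives count twice.

Several ideas are borrowed.

- Nested layers that strain one another are used in [8, 9].
- Time reversal of a smoothing effect goes back to [11, 2, 3].
- Backward estimates under a one-sided condition are central in [20, 23].
- Damping by stable stratification is exploited in [12].
- The unknown $u-\mathcal S\theta$ in Section 6 is the velocity form of the good unknown of [15].

Section 2 contains tools and proves Proposition 1.1. Section 3 studies the relaxation of a pinch, and Section 4 builds one exact layer. Sections 5 and 6 prove Theorems 1.3 and 1.2.

**Notation.** We write $\langle y\rangle=(1+y^2)^{1/2}$, $[f]_\beta$ for the Hölder seminorm, $\mathbb P$ for the Leray projector, and $\Delta_j$ ($j\in\mathbb Z$) for homogeneous dyadic blocks. In the variables $(X,Y)$ we set $\{f,g\}=f_Yg_X-f_Xg_Y$.

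## 2. Tools

### 2.1. Dyadic estimates and the local theory

**Lemma 2.1.** *Let $T_j=m(2^{-j}D)$ with $m\in C_c^\infty(\mathbb R^2\setminus\{0\})$, and let $\operatorname{div}u=0$. For $\beta,\beta',\kappa\in(0,1)$,*
$$\|[T_j,u\cdot\nabla]f\|_\infty\lesssim2^{j(1-\beta-\beta')}[u]_\beta[f]_{\beta'},\qquad
\|[T_j,u\cdot\nabla]u\|_\infty\lesssim2^{-j(1+\kappa)}\|u\|^2_{C^{1,\kappa}}, \tag{2.1}$$
$$\|[T_j,u\cdot\nabla]\Delta_kf\|_\infty\lesssim2^{-|j-k|}\|\nabla u\|_\infty\|\Delta_kf\|_\infty. \tag{2.2}$$
*If $f$ vanishes at infinity, has spectrum in $|\xi|\sim2^j$, and solves $\varepsilon(\partial_t+u\cdot\nabla)f+\Lambda^{2\alpha}f=g$, then*
$$\varepsilon\tfrac d{dt}\|f\|_\infty+c2^{2\alpha j}\|f\|_\infty\le\|g\|_\infty. \tag{2.3}$$

*Proof.* Let $h_j$ be the kernel of $T_j$. As in [7],
$$[T_j,u\cdot\nabla]f(x)=\int\nabla h_j(x-y)\cdot(u(y)-u(x))\,(f(y)-f(x))\,dy .$$
This gives (2.1). For the second bound, subtract the quadratic Taylor term, whose integral vanishes. The formula also gives (2.2) for $k\le j+C$. For larger $k$ the commutator equals $T_j\operatorname{div}(u\Delta_kf)$, and only frequencies $\sim2^k$ of $u$ contribute.

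Estimate (2.3) is the maximum principle of [22]. By scaling take $j=0$. Choose a nonzero Schwartz function $k\ge0$ whose spectrum is close to the origin. At a maximum point $x$ of $f$,
$$\Lambda^{2\alpha}f(x)\ge c\int(f(x)-f(x-y))k(y)\,dy=c'f(x).\qquad\square$$

*Proof of Proposition 1.1.* Let $\varepsilon>0$. Smooth solutions satisfy
$$\|\theta(t)\|_{C^{\gamma+\kappa}}\le\|\theta_0\|_{C^{\gamma+\kappa}}e^{\int_0^t\|\nabla u\|_\infty},\qquad \|u(t)\|_2\le\|u_0\|_2+t\|\theta_0\|_2/\varepsilon .$$
By (2.1) and (2.3) with $T_j=\Delta_j\mathbb P$, they also satisfy
$$\|u(t)\|_{C^{1,\kappa}}\lesssim\|u(t)\|_2+\|u_0\|_{C^{1,\kappa}}+\sup_{[0,t]}\|\theta\|_{C^{\gamma+\kappa}}+\int_0^t\|u\|_{C^{1,\kappa}}^2 .$$
These bounds close on a short interval. Smooth solutions persist while $\int\|\nabla u\|_\infty<\infty$, so existence follows by mollifying the data. For $\varepsilon=0$, use $\|\mathcal S\theta\|_{L^2\cap C^{1,\kappa}}\lesssim\|\theta\|_{L^1\cap C^{\gamma+\kappa}}$.

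For uniqueness put $\|f\|_\flat=\sum_j2^{-2\alpha j}\|\Delta_jf\|_\infty$. If $\operatorname{div}v=0$, then
$$\|\Delta_j(v\cdot\nabla\Delta_k\theta)\|_\infty\lesssim2^{\min(j,k)}\|v\|_\infty\|\Delta_k\theta\|_\infty,$$
$$\|\Delta_j(\Delta_kv\cdot\nabla u)\|_\infty\lesssim2^{\min(0,j-k)}\|\nabla u\|_\infty\|\Delta_kv\|_\infty .$$
Hence $\|v\cdot\nabla\theta\|_\flat\lesssim\|v\|_\infty\|\theta\|_{C^{\gamma+\kappa}}$ and $\|v\cdot\nabla u\|_\flat\lesssim\|\nabla u\|_\infty\|v\|_\flat$. By (2.2) and (2.3), the difference $(r,v)$ of two solutions with the same data obeys
$$\|r(t)\|_\flat\le C\int_0^t(\|r\|_\flat+\|v\|_\infty),\qquad
\varepsilon\|v(t)\|_\flat+\int_0^t\|v\|_\infty\le C\int_0^t(\|r\|_\flat+\varepsilon\|v\|_\flat).$$
Gronwall's lemma gives $r=v=0$. $\square$

The same proof gives a unique local Lipschitz solution of (1.2). It continues as long as its Lipschitz norm stays bounded.

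### 2.2. Hardy and multiplier estimates

For $\delta>0$ set $\nabla_\delta=(\delta\partial_X,\partial_Y)$, $\Lambda_\delta=|\nabla_\delta|$, and
$$\|\phi\|_*=\|\Lambda_\delta^{1+\alpha}\phi\|_2,\qquad \|\phi\|_{**}=\|\phi\|_*+\|\langle Y\rangle^{-1-\alpha}\phi\|_2 .$$
Since $\alpha<\frac12$, the one-dimensional fractional and classical Hardy inequalities give, uniformly in $\delta$,
$$\||Y|^{-\alpha}f\|_2\lesssim\|\Lambda_\delta^\alpha f\|_2,\qquad
\||Y|^{-1-\alpha}\phi\|_2\lesssim\|\phi\|_*\quad\text{if }\phi|_{Y=0}=0. \tag{2.4}$$
We also use the dual inequalities, the second one for functions odd in $Y$.

**Lemma 2.2.** *The following hold with constants depending only on $\alpha$.*

1. *$\|\Lambda_\delta^\alpha f\|_2\lesssim\|\langle Y\rangle^{-\alpha}f\|_2+\|\langle Y\rangle^{1-\alpha}\nabla_\delta f\|_2$. This includes the case $\delta=0$.*
2. *If $|\nabla_\delta^jm|\le\langle Y\rangle^{-j}$ for $j\le2$, then $\|m\phi\|_*\lesssim\|\phi\|_{**}$.*
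3. *There is $\sigma\in(0,\frac1{10})$ such that, for $\Omega=(1+X^2+Y^2)^{\sigma/2}$, $\delta\le1$ and $\varphi$ odd in $Y$,*
$$\int\Omega^2\varphi\,\Lambda_\delta^{2+2\alpha}\varphi\ge\tfrac12\|\Omega\varphi\|_*^2 .$$

*Proof.* Rescale $X$ so that $\Lambda_\delta=\Lambda$, and use
$$\|\Lambda^\alpha f\|_2^2=c\iint\frac{|f(P)-f(Q)|^2}{|P-Q|^{2+2\alpha}}\,dP\,dQ .$$
Splitting at $|P-Q|=\langle Y\rangle/2$ gives (1). The case $\delta=0$ is the same argument in one dimension.

For (2), write $\nabla(m\phi)=m\nabla\phi+\phi\nabla m$ and apply (1) to the second term. For the first term, use (2.4) and
$$\int|m(P)-m(Q)|^2|P-Q|^{-2-2\alpha}dQ\lesssim\langle Y\rangle^{-2\alpha}.$$

For (3), put $\phi=\Omega\varphi$ and $f_\pm=\nabla\phi\pm\phi\nabla\log\Omega$. The integral equals $\int f_+\cdot\Omega\Lambda^{2\alpha}(\Omega^{-1}f_-)$. By (1) and (2.4), $\|\Lambda^\alpha(f_\pm-\nabla\phi)\|_2\lesssim\sigma\|\phi\|_*$.

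The operator $\Omega\Lambda^{2\alpha}\Omega^{-1}-\Lambda^{2\alpha}$ has kernel $c(1-\Omega(P)/\Omega(Q))|P-Q|^{-2-2\alpha}$. For $\sigma\le\alpha$, the horizontal integral of its modulus is at most
$$C\sigma\min(z,z^\alpha)|Y-Y'|^{-1-2\alpha},\qquad z=\frac{|Y-Y'|}{\min(|Y|,|Y'|)} .$$
After multiplication by $|Y|^\alpha|Y'|^\alpha$, this kernel is homogeneous of degree $-1$ and passes Schur's test with $|Y|^{-1/2}$. By (2.4), the operator contributes $O(\sigma)\|\phi\|_*^2$. Now take $\sigma$ small. $\square$

## 3. Relaxation of a pinched stratification

### 3.1. The profile and the model equation

Fix a smooth odd function $\Theta_*$ with $\Theta_*'>0$ and $\Theta_*(Y)=Y^\gamma$ for $Y\ge1$. Fix $a_*\in C_c^\infty(0,1)$ with $0\le a_*\le1$ and $\int a_*=\frac12$. For $0<a\le\frac1{100}$ and $s_1\ge1$, define
$$A(s)=a\int_0^sa_*(s'/s_1)\,ds',\qquad H=e^{A(s+\log\langle X\rangle)-A(s)},\qquad \bar\Theta=H^\gamma\Theta_*(Y/H),\qquad G=\bar\Theta_Y .$$
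Then $1\le H\le\min(\langle X\rangle^a,e^{s_1})$ and $G\approx(H+|Y|)^{-2\alpha}$. The function $b=\bar\Theta$ satisfies
$$|\partial_Y^jb|\lesssim(H+|Y|)^{\gamma-j},\qquad
|\partial_X^i\partial_Y^jb|\lesssim a\langle X\rangle^{-i}H^{\gamma-j}\mathbf 1_{|Y|\le H}\quad(i\ge1). \tag{3.1}$$
Let $\mathcal T=\partial_s-X\partial_X-A'(s)(Y\partial_Y-\gamma)$. A direct computation gives
$$F:=\mathcal T\bar\Theta=A'(s+\log\langle X\rangle)\,\langle X\rangle^{-2}\,(\gamma-Y\partial_Y)\bar\Theta .$$
Both $F$ and $\bar\Theta_X$ are supported in $\{|Y|\le H,\ |X|\le e^{s_1}\}$, and both vanish for $s\ge s_1$.

On an interval $[0,s_*]$, let $\delta(s)>0$ be continuous and let $\mu(s)$ be smooth. Assume that, for a constant $\delta_*$,
$$\delta^2\le\mu\le\delta\le\delta_*,\qquad |\mu'|\le\mu,\qquad e^{s_1}\le\delta_*^{-1/2}. \tag{3.2}$$
For an integer $q\ge2$ put $\mathcal Z=\langle\mu Y\rangle\partial_X$, $\mathcal H=(-\mathcal Z^2)^q$ and $\nu=\delta_*^{q/4}$. We solve
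$$\mathcal Tr+\{\varphi,\bar\Theta+r\}+\nu\mathcal Hr=-F,\qquad
\Lambda_\delta^{2+2\alpha}\varphi=\partial_X(\bar\Theta+r),\qquad r(0)=0, \tag{3.3}$$
with $r$ symmetric and $\varphi$ odd in both variables. The term $\nu\mathcal Hr$ is artificial and will be removed in Section 4.

We differentiate with three *light* and two *heavy* vector fields:
$$Z_1=\partial_Y,\quad Z_2=Y\partial_Y,\quad Z_3=X\partial_X;\qquad Z_4=\partial_X,\quad Z_5=\mu Y\partial_X .$$
A word $Z^I$ with $h$ heavy and $l$ light letters has *type* $(h,l)$ and *weight* $|I|=2h+l$. Set $k=4q+16$ and
$$\|g\|=\|G^{-1/2}g\|_2,\qquad E=\sum_{|I|\le k}\|Z^Ir\|^2,\qquad D=\sum_{|I|\le k}\|Z^I\varphi\|_{**}^2 .$$
Sobolev's inequality on rectangles with sides $\langle X\rangle/2$ and $\langle Y\rangle/2$ gives, for $|I|+j+2i\le k-3$,
$$|\partial_Y^j\mathcal Z^iZ^Ir|\lesssim\sqrt{EG}\,\langle X\rangle^{-1/2}\langle Y\rangle^{-j-1/2},\qquad
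|\partial_Y^j\mathcal Z^iZ^I\varphi|\lesssim\sqrt D\,\langle Y\rangle^{1-j}. \tag{3.4}$$
The constants here depend only on $\alpha$ and $|I|+j+2i$.

**Proposition 3.1.** *For every $q$ there is $a>0$ such that, if $\delta_*$ is small enough in terms of $\alpha$ and $q$, then (3.3) has a solution on $[0,s_*]$ with*
$$E\le e^{-(s-s_1)_+/2},\qquad |r_Y(s,0,0)|\le\tfrac1{10}\Theta_*'(0),\qquad D\le\delta^{-3},\qquad\int_0^{s_*}D\,ds\le s_1. \tag{3.5}$$
*Moreover, with $C$ depending only on $\alpha$,*
$$\sup_s\|\Omega r\|^2+\int_0^{s_*}\|\Omega\varphi\|_*^2\,ds\le e^{C(s_*+s_1)}. \tag{3.6}$$

### 3.2. Proof of Proposition 3.1

In Steps 1–4, constants depend only on $\alpha$ and $q$. Order the types lexicographically. The nonzero brackets are
$$[Z_1,Z_2]=Z_1,\quad[Z_1,Z_5]=\mu Z_4,\quad[Z_2,Z_5]=Z_5,\quad[Z_4,Z_3]=Z_4,\quad[Z_5,Z_3]=Z_5 .$$
So reordering a word produces only words of lower type. Proper subwords also have lower type.

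For a type $\tau$, let $E_\tau$, $D_\tau$ and $V_\tau$ be the sums of $\|Z^Ir\|^2$, $\|Z^I\varphi\|_*^2$ and $\nu\|\mathcal Z^qZ^Ir\|^2$ over the words of that type. Put
$$\mathcal L_\tau=a^2\mathbf 1_{s\le s_1}+\sum_{\tau'<\tau}(E_{\tau'}+D_{\tau'}+V_{\tau'}),\qquad \|g\|_\sharp=\|\Lambda_\delta^{-1-\alpha}g_X\|_2 .$$

We use two elementary facts. First, each $Z_i$ preserves the bounds (3.1). Second, $G$ varies by a bounded factor on horizontal intervals of length $\langle\mu Y\rangle$, so
$$z^j\|\mathcal Z^jg\|\lesssim\|g\|+z^q\|\mathcal Z^qg\|\qquad(0<z\le1,\ j\le q). \tag{3.7}$$

**Step 1. The elliptic relation.** We claim that, for $I$ of type $\tau$,
$$\partial_XZ^Ir=\Lambda_\delta^{2+2\alpha}Z^I\varphi+R_I,\qquad
\|\Lambda_\delta^{-1-\alpha}R_I\|_2^2\lesssim a^2\mathbf 1_{s\le s_1}+\sum_{\tau'<\tau}D_{\tau'}. \tag{3.8}$$
Because $\mu\le\delta$, iterated commutators of the $Z_i$ with $\Lambda_\delta^{2+2\alpha}$ are Fourier multipliers bounded by $C|(\delta\xi_1,\xi_2)|^{2+2\alpha}$. Commutators with $\partial_X$ give terms $\partial_XZ^Jr$ of lower type, which are handled by induction.

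For the source, oddness gives $\bar\Theta_X=f_Y$ with $f$ supported in $|Y|\le H$. Thus $Z^I\bar\Theta_X=\partial_Yf_1+\mu\partial_Xf_2$, where $|f_i|\lesssim aH^2\langle X\rangle^{-1}\mathbf 1_{|Y|\le H}$. Since $\||Y|^\alpha f_i\|_2\lesssim a$, the dual of (2.4) proves (3.8).

If $Z^I$ does not contain $Z_1$, then $Z^I\varphi$ vanishes on $Y=0$. Otherwise we move $Z_1$ to the front. In both cases (2.4) applies, and
$$\|Z^I\varphi\|_{**}^2+\|Z^Ir\|_\sharp^2\lesssim D_\tau+\mathcal L_\tau. \tag{3.9}$$
Conversely, $\|g\|_\sharp\lesssim\delta^{-1}\||Y|^\alpha g\|_2\lesssim\delta^{-1}\|g\|$. So (3.8) also gives
$$D\lesssim\delta^{-2}E+a^2. \tag{3.10}$$

**Step 2. A trilinear estimate.** Suppose that $b$ and $m=b_Y/G$ satisfy
$$|b_X|\le M\sqrt G\langle Y\rangle^{-\alpha},\qquad |m_X|\le M\langle Y\rangle^{-1},\qquad |\nabla_\delta^jm|\le M\langle Y\rangle^{-j}\quad(j\le2). \tag{3.11}$$
Integration by parts gives
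$$\int\{\phi,b\}\frac gG=\int\phi_Yb_X\frac gG+\int m\phi\,g_X+\int m_X\phi\,g .$$
By (2.4) and Lemma 2.2(2),
$$\Big|\int\{\phi,b\}\frac gG\Big|\lesssim M\|\phi\|_{**}\big(\|g\|+\|g\|_\sharp\big). \tag{3.12}$$

By (3.1), every $b=Z^J\bar\Theta$ satisfies (3.11) with $M\lesssim1$.

If $b=Z^Jr$ and $|J|\le k-8$, then (3.4) gives the bound on $b_X$ and
$$|\partial_Y^j\mathcal Z^im|\lesssim\sqrt E\langle Y\rangle^{-j-1}\qquad(i+j\le2).$$
Since $\delta^2\langle\mu Y\rangle^{-2}\le\langle Y\rangle^{-1}$, condition (3.11) holds with $M\lesssim\sqrt E$.

**Step 3. The dissipation controls heavy derivatives.** We claim that, for $\tau=(h,l)$ with $h\ge1$ and for small $\delta_*$,
$$4hE_\tau\le\tfrac12(D_\tau+V_\tau)+C\mathcal L_\tau. \tag{3.13}$$
After reordering, it suffices to estimate $f=Z_ig$, where $i\in\{4,5\}$ and $g=Z^Jr$ has type $(h-1,l)$. Applying at most two light letters to $g$ gives words of weight at most $k$ and of type lower than $\tau$.

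Set $\mathsf c=\langle X\rangle^{-2}/G$ if $i=4$, and $\mathsf c=\mu Y/G$ if $i=5$. Then $|\mathsf c_X|\lesssim1/G$, and
$$\|f\|^2\le\|Z_3g\|^2+\int\mathsf c\,fg_X\le\|Z_3g\|^2+C\|f\|\|g\|+\|f\|_\sharp\|\mathsf cg\|_* .$$
Lemma 2.2(1) in $Y$ and interpolation in $X$ give
$$\|\mathsf cg\|_*\lesssim\sum_{j\le2}\Big(\|\langle Y\rangle^{j-1-\alpha}\partial_Y^j(\mathsf cg)\|_2+\delta^{1+\alpha}\|\langle\mu Y\rangle^{-1-\alpha}\mathcal Z^j(\mathsf cg)\|_2\Big).$$

Multiplied by $\sqrt G$, the function $\mathsf c$ and its derivatives along $\langle Y\rangle\partial_Y$ and $\mathcal Z$ are $O(\langle Y\rangle^\alpha)$ for $i=4$. For $i=5$ they are $O(\mu H^\alpha\langle Y\rangle^{1+\alpha})$. By (3.2), $\mu H^\alpha\le1$ and $\delta^{1+\alpha}\mu^{-\alpha}H^\alpha\le\delta_*^{1/4}$. Hence, using (3.7) with $z=\delta_*^{1/8}$,
$$\|\mathsf cg\|_*^2\lesssim\mathcal L_\tau+\delta_*^{1/2}\big(\|\mathcal Zg\|^2+\|\mathcal Z^2g\|^2\big)\lesssim\mathcal L_\tau+\delta_*^{1/4}(E_\tau+V_\tau).$$
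Now (3.9) and Young's inequality give (3.13).

**Step 4. The energy inequality.** Let $g=Z^Ir$ and $\phi=Z^I\varphi$ have type $\tau=(h,l)$. Apply $Z^I$ to (3.3) and integrate against $g/G$.

*The scaling term.* We have $Z^I\mathcal T=(\mathcal T-c_I)Z^I$ with $c_I\le ka+2h$. The quantities $\partial_s\log G$, $X\partial_X\log G$ and $A'$ are $O(a)$. Therefore
$$\int\frac{g\,\mathcal Tg}G=\frac12\frac d{ds}\|g\|^2+\Big(\frac12+O(a)\Big)\|g\|^2 .$$
The source satisfies $\|Z^IF\|\lesssim a\mathbf 1_{s\le s_1}$.

*The artificial term.* Heavy letters commute with $\mathcal H$. Commutators with light letters have the form $c(Y)\mathcal Z^{2q}Z^Jr$, with $c$ bounded and $J$ of lower type. Integrate by parts $q$ times and use (3.7) and $|\mathcal Z^jG^{-1}|\lesssim a/G$ for $j\ge1$. The contribution is at least
$$\tfrac\nu2\|\mathcal Z^qg\|^2-\tfrac1{100}\|g\|^2-C\mathcal L_\tau .$$

*The linear bracket.* Each $Z_i$ has constant divergence, so
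$$Z_i\{f,b\}=\{Z_if,b\}+\{f,Z_ib\}-(\operatorname{div}Z_i)\{f,b\}.$$
The principal part of $Z^I\{\varphi,\bar\Theta\}$ is $\phi_Y\bar\Theta_X-G\phi_X$. The first term contributes $O(a\|\phi\|_*\|g\|)$. By (3.8), the second contributes
$$\int\phi g_X\ge\tfrac34\|\phi\|_*^2-C\mathcal L_\tau .$$
In every other term a proper subword acts on $\varphi$. By (3.12), such terms contribute $O\big(\mathcal L_\tau^{1/2}(\|g\|+\|g\|_\sharp)\big)$.

*The nonlinear bracket.* Consider $\{Z^{J'}\varphi,Z^Jr\}$ with $|J'|+|J|\le k$. There are three cases.

- If $J=I$, then $J'$ is empty. Integrate by parts and use $|\{\varphi,\log G\}|\lesssim\sqrt D$.
- If $|J|\le k-8$, use (3.12).
- Otherwise $|J'|\le7$ and $|J|\le k-1$. By (3.4), $\phi'=Z^{J'}\varphi$ satisfies $|\phi'_X|\lesssim\sqrt D\langle Y\rangle$ and $|\phi'_Y|+|\phi'_{XY}|\lesssim\sqrt D$. If $J'$ contains a heavy letter, then $\partial_XZ^Jr$ has weight at most $k$. If it does not, then $\phi'$ is odd in $X$, so $|\phi'_Y|\lesssim\sqrt D|X|$. In both situations $\|\{\phi',Z^Jr\}\|\lesssim\sqrt{DE}$.

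Each case contributes $O(\sqrt E(E+D))$.

Summing over the words of type $\tau$ and using (3.9) and (3.13), we obtain
$$\dot E_\tau+\tfrac34E_\tau+\tfrac12(D_\tau+V_\tau)\le C\mathcal L_\tau+C(a+\sqrt E)(E+D).$$
Let $\mathcal E=\sum\varpi_\tau E_\tau$, with positive constants $\varpi_\tau$ that decrease fast enough in $\tau$. Then $\mathcal E\approx E$. While $a+\sqrt E$ is small,
$$\dot{\mathcal E}+\tfrac12\mathcal E+cD\le Ca^2\mathbf 1_{s\le s_1}.$$
For small $a$, a continuity argument gives $E\le Ca^2e^{-(s-s_1)_+/2}$ and $\int D\le Ca^2s_1$. Together with (3.4) and (3.10), this is (3.5).

For fixed parameters, (3.10) shows that $r\mapsto\varphi$ loses no derivative. Freezing $\varphi$ and iterating the resulting linear transport-diffusion equation therefore gives a local solution. The iterates are bounded in $E$ by the estimates above, with constants depending on $\min\delta$, and they contract in $\|\cdot\|$. The a priori bound extends the solution to $[0,s_*]$.

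**Step 5. Spatial decay.** Integrate (3.3) against $\Omega^2r/G$. This is justified by first using bounded weights with the same logarithmic derivative bounds. By Lemma 2.2(3), (2.4) and $|\Omega_X|\le\Omega/\langle Y\rangle$,
$$-\int\Omega^2r\varphi_X=\int\Omega^2\varphi\,\big(\Lambda_\delta^{2+2\alpha}\varphi-\bar\Theta_X\big)+2\int\Omega\Omega_X\varphi r\ge\tfrac13\|\Omega\varphi\|_*^2-C\|\Omega r\|^2-C .$$
The artificial term is at least $-C_q\nu\|\Omega r\|^2\ge-\|\Omega r\|^2$. The term $\{\varphi,r\}$ contributes $O(\sqrt D\|\Omega r\|^2)$ after integration by parts. The other terms are treated as in Step 4. With $C$ depending only on $\alpha$, we get
$$\tfrac d{ds}\|\Omega r\|^2+\tfrac12\|\Omega\varphi\|_*^2\le C(1+\sqrt D)\|\Omega r\|^2+C .$$
Gronwall's lemma proves (3.6). $\square$

## 4. One layer in an external strain

**Proposition 4.1.** *There are $\eta,c_0\in(0,\frac1{10})$ and $C_1,L_*\ge1$, depending only on $\alpha$, with the following property. For $L\ge L_*$, $\lambda=e^L$ and $\ell>0$, there is a symmetric $\rho^*\in C_c^\infty$ with $\rho^*(0,\ell)=\lambda^{\gamma(1-\eta)}\ell^\gamma$ for which the statement below holds.*

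*Let $\rho$ be a symmetric Lipschitz solution on $[0,t_*]\subset[0,1]$ of*
$$\partial_t\rho+\big(\mathcal S\rho+\dot\Sigma(t)(-x_1,x_2)+\mathsf w\big)\cdot\nabla\rho=0,\qquad\rho(0)=\rho^*.$$
*Assume that $\mathsf w$ is symmetric, that $\Sigma$ is absolutely continuous, and that for some Lipschitz function $S$,*
$$\Sigma(0)=S(0)=0,\quad|\Sigma-S|\le\sqrt L,\quad S\le L,\quad0\le\dot S\le\lambda^{4\eta^2},\quad\int_0^{t_*}\|\nabla\mathsf w\|_\infty\le\lambda^{-C_1}. \tag{4.1}$$
*Then:*

**(a)** *$\rho(t)$ is supported in $\{\ell\lambda^{-C_1}\le|x|\le\ell\lambda^{C_1}\}$, and $\|\nabla\rho(t)\|_\infty\le\ell^{\gamma-1}\lambda^{C_1}$.*

**(b)** *We have $\big|\int_0^t\partial_2(\mathcal S\rho)_2(t',0)\,dt'-\hat S(t)\big|\le1$ for a function $\hat S$ with*
$$\hat S(0)=0,\qquad0\le\tfrac d{dt}\hat S\le\lambda^{4\eta^2}e^{9\sqrt L},\qquad\hat S\le c_0L,\qquad\hat S(t)=c_0L\ \text{ for }t\ge\lambda^{-\eta^2/2}.$$

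**(c)** *If $S(t)\ge(1-\frac\eta2)L$, then $[\rho(t)]_\beta\le\lambda^{-\gamma\eta/3}\ell^{\gamma-\beta}$ for $\gamma\le\beta\le1-\alpha$.*

Throughout this section, $C$ and $c$ depend only on $\alpha$. In particular they do not depend on $\eta$, $q$ or $a$. The number $L_*$ is chosen last.

### 4.1. Similarity variables

Put $s_1=\eta^2L$, $K_0=\lambda^{\gamma(1-\eta)}$ and $p=4-\gamma$. Define $\delta_0$ by $K_0\delta_0^2=e^{3s_1}$. Write
$$\rho=K\ell_2^\gamma\,\Theta\big(s,x_1/\ell_1,x_2/\ell_2\big),$$
where
$$K=K_0e^{-\gamma\Sigma},\qquad\ell_1=\ell\delta_0^{-1}e^{s-\Sigma},\qquad\ell_2=\ell e^{\Sigma+A(s)},\qquad\delta=\ell_2/\ell_1,$$
and the new time is defined by $s(0)=0$ and $\dot s=K\delta^2=e^{3s_1+p\Sigma+2A(s)-2s}$. The equation becomes
$$\mathcal T\Theta+\{\Psi,\Theta\}+W\cdot\nabla\Theta=0,\qquad\Lambda_\delta^{2+2\alpha}\Psi=\Theta_X, \tag{4.2}$$
where $W$ is the rescaled field $\mathsf w$. The external strain now appears only through $\delta$.

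The equation for $s$ gives $e^{2s-2A}\approx1+e^{3s_1}\int_0^te^{p\Sigma}$. By (4.1),
$$\frac{e^{pS(t)}-1}{p\,e^{4s_1}}\le\int_0^te^{pS}\le e^{pS(t)} .$$
It follows that
$$|2s-pS|\le Cs_1,\qquad\dot s\le e^{4s_1+9\sqrt L},\qquad s\ge s_1\ \text{ for }t\ge e^{-s_1/2}. \tag{4.3}$$
Consequently $|\log(\delta/\bar\delta)|\le Cs_1$, where
$$\bar\delta(s)=\exp\big(\gamma s/p-\gamma(1-\eta)L/2\big).$$

Let $s_2=\frac p2(1-2\eta)L$. For small $\eta$ the evolution has two phases.

- **Phase I: $s\le s_2$.** Condition (3.2) holds with $\mu=\bar\delta^{3/2}$ and $\delta_*=\lambda^{-\gamma\eta/4}$. Let $(r,\varphi)$ be given by Proposition 3.1, and set $P=\lambda^2$. Note that $\mu\ge P^{-1}$.
- **Phase II: $s\ge s_2$.** Set $P=\lambda^{5\eta}$. This phase may be empty.

Each phase has length at most $\log P$ in the variable $s$, and $P^{-1}\le\delta\le P$ on it.

### 4.2. A compactly supported approximation

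Let $R=\lambda^M$, with $M$ large and fixed below. Let $\chi_0$ be a smooth even cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Choose a smooth even $\chi_1$ such that

- $\chi_1=1$ on $[0,R]$ and $\chi_1=0$ beyond $2R^2$;
- $|y^j\chi_1^{(j)}|\le C$ for $j\le2$;
- $(y^\gamma\chi_1)'\ge-CR^{-\gamma}y^{-2\alpha}$ for $y>0$.

To construct it, let $y^\gamma\chi_1$ level off on $[R,2R]$ and descend to zero on $[R^2,2R^2]$. Set
$$\tilde\Theta=\chi_0(e^sX/R^{20})\,\chi_1(e^{A(s)}Y)\,\bar\Theta .$$
Both cutoffs commute with $\mathcal T$, so $\mathcal T\tilde\Theta=F$. We define $\rho^*$ by
$$\Theta(0)=\big(1-\chi_0(R|(X,Y)|)\big)\tilde\Theta(0).$$
This datum does not depend on $\Sigma$ or $\mathsf w$, and it has the stated value at $(0,\ell)$.

With $\chi=\chi_0(|(X,Y)|/\sqrt R)$, define
$$(\Theta^a,\varphi^a)=(\tilde\Theta+\chi r,\ \chi\varphi)\ \text{ in Phase I},\qquad(\Theta^a,\varphi^a)=(\tilde\Theta,0)\ \text{ in Phase II}.$$
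Then $[\Theta^a]_\beta\le C$ for $\gamma\le\beta\le1$. The residuals are
$$F_1=\mathcal T\Theta^a+\{\varphi^a,\Theta^a\},\qquad F_2=\Theta^a_X-\Lambda_\delta^{2+2\alpha}\varphi^a .$$

In Phase II, $F_1=0$. In Phase I,
$$F_1=-\nu\chi\mathcal Hr-(X\chi_X+A'Y\chi_Y)r-G\chi_X\varphi+\big(\{\chi\varphi,\chi r\}-\chi\{\varphi,r\}\big).$$
The last three terms are supported where $|(X,Y)|\sim\sqrt R$. In the last one, bound $r$ and $\nabla r$ by (3.4). Then (2.4) gives
$$\|F_1\|\le C_q\nu+C\delta^{-1}R^{-\sigma/2}\big(\|\Omega r\|+\|\Omega\varphi\|_*\big).$$

Next,
$$F_2=(\tilde\Theta_X-\bar\Theta_X)-\partial_X((1-\chi)r)+\Lambda_\delta^{2+2\alpha}((1-\chi)\varphi),$$
where only the first term is present in Phase II. That term comes from the derivative of the horizontal cutoff. It is odd in $Y$, and $\||Y|^{1+\alpha}(\tilde\Theta_X-\bar\Theta_X)\|_2\le\lambda^CR^{-1}$. After applying $\Lambda_\delta^{-1-\alpha}$, the other two terms obey in $L^2$ the bound just stated for $F_1$. For the last one, use Lemma 2.2(2) with $m=(1-\chi)/\Omega$.

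By (3.6), on each phase,
$$\int\|F_1\|\,ds+\Big(\int\|\Lambda_\delta^{-1-\alpha}F_2\|_2^2\,ds\Big)^{1/2}\le\lambda^C(\nu+R^{-\sigma/2}). \tag{4.4}$$
We take $C_1$ so large that (4.1) implies $\int\|\nabla W\|_\infty ds\le R^{-40}$.

### 4.3. Stability with a polynomial loss

On each phase put
$$\Gamma=\tilde\Theta_Y+P^{-2}\langle Y\rangle^{-2\alpha},\qquad\|f\|_\Gamma=\|\Gamma^{-1/2}f\|_2 .$$
For large $M$ we have $\frac12P^{-2}\langle Y\rangle^{-2\alpha}\le\Gamma\le C$. On $\operatorname{supp}\chi$ we have $G\le\Gamma\le CG$.

Let $\varrho=\Theta-\Theta^a$ and $\phi=\Psi-\varphi^a$. If the phase starts at $s'$, define
$$\mathfrak e=\|\varrho(s')\|_\Gamma+\int\|F_1+W\cdot\nabla\Theta^a\|_\Gamma\,ds+\Big(\int\|\Lambda_\delta^{-1-\alpha}F_2\|_2^2\,ds\Big)^{1/2}.$$

**Lemma 4.2.** *There are $C_0,c>0$, depending only on $\alpha$, with the following property. Suppose that $[\Theta(s')]_\beta\le P$ for $\beta=1$ or $\beta=1-\frac\alpha2$, and that $P^{C_0}\mathfrak e^c\le P^{-4}$. Then on this phase the flow of (4.2) is $P^{C_0}$-bi-Lipschitz, and*
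$$\sup_s\big(\|\varrho\|_\Gamma+\|\varrho\|_{C^{\beta-\alpha/2}}\big)+\int\|\nabla^2\phi\|_\infty\,ds\le P^{C_0}\mathfrak e^c .$$

*Proof.* We argue by continuity, assuming $\int\|\nabla^2\phi\|_\infty ds\le P^{-3}$. Put $v=\nabla^\perp\phi+W$. Symmetry gives $|v_1|\le\|\nabla v\|_\infty|X|$ and $|v_2|\le\|\nabla v\|_\infty|Y|$. In Phase II read $D=0$ below. In both phases $\int(1+\sqrt D)\,ds\le C\log P$.

*The flow.* Let $y=\langle Y\rangle/\langle\mu Y\rangle\in[1,P]$ in Phase I, and $y=1$ in Phase II. By (3.4),
$$\langle Y\rangle^{-1}|\varphi^a_X|+|\varphi^a_{XY}|+y|\varphi^a_{YY}|+y^{-1}|\varphi^a_{XX}|\le C\sqrt D .$$
So lengths in the metric $dX^2+y^{-2}dY^2$ change at a rate at most $C(1+\sqrt D+P\|\nabla v\|_\infty)$. The flow is therefore $P^C$-bi-Lipschitz, and $[\varrho]_\beta\le P^C$.

*The energy.* The difference satisfies
$$\mathcal T\varrho+(\nabla^\perp\varphi^a+v)\cdot\nabla\varrho+\{\phi,\Theta^a\}=-F_1-W\cdot\nabla\Theta^a,\qquad\Lambda_\delta^{2+2\alpha}\phi=\varrho_X+F_2 .$$
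Integrate against $\varrho/\Gamma$. Since the cutoffs commute with $\mathcal T$, the derivative of $\log\Gamma$ along the flow is bounded by $C(1+\sqrt D+P^2\|\nabla v\|_\infty)$.

The principal term is
$$-\int\frac{\tilde\Theta_Y}\Gamma\phi_X\varrho=\|\phi\|_*^2-\int\phi F_2+P^{-2}\int\frac{\langle Y\rangle^{-2\alpha}}\Gamma\phi_X\varrho .$$
Since $P^{-1}\le\delta$, estimate (2.4) bounds the last term by $C\|\phi\|_*\|\varrho\|_\Gamma$. The term $\phi_Y\tilde\Theta_X$ obeys the same bound, because $|\tilde\Theta_X|\le C\sqrt\Gamma\langle Y\rangle^{-\alpha}$.

In Phase I the term $\{\phi,\chi r\}$ remains. Apply (3.12) with $\Gamma$ in place of $G$, and use $\|\varrho\|_\sharp\le\|\phi\|_*+\|\Lambda_\delta^{-1-\alpha}F_2\|_2$. The constant in (3.12) is $C\sqrt E$. By Step 4 above, $\sqrt E\le C_qa$, so we may choose $a$ to make this constant at most $\frac1{10}$.

Gronwall's lemma now gives
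$$\sup_s\|\varrho\|_\Gamma^2+\int\|\phi\|_*^2\,ds\le P^C\mathfrak e^2 .$$

*Interpolation.* From $\|\varrho\|_2\le P^C\mathfrak e$ and $[\varrho]_\beta\le P^C$ we get $\|\varrho\|_{C^{\beta-\alpha/2}}\le P^C\mathfrak e^c$. Hence $[\Theta]_{1-\alpha}\le P^C$, and so $[\nabla^2\Psi]_\alpha\le P^C$. By (3.4) and (3.5), also $[\nabla^2\varphi^a]_\alpha\le P^C$. Interpolating between $\dot H^{1+\alpha}$ and $\dot C^{2+\alpha}$ yields
$$\int\|\nabla^2\phi\|_\infty\,ds\le P^C\mathfrak e^c .$$
This improves the assumed bound and closes the argument. $\square$

### 4.4. Proof of Proposition 4.1

We choose the constants in the following order.

1. Fix $\eta$ small enough for Section 4.1, and so that $5\eta(C_0+4)<c/4$.
2. Fix $q$ and $M$ so that the right side of (4.4) is at most $\lambda^{-M_0}$, where $M_0=(2C_0+9)/c+1$.
3. Fix $a$ in terms of $q$, as required by Proposition 3.1 and Lemma 4.2.

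In Phase I, $\|\varrho(0)\|_\Gamma\le CR^{-1}$ and $[\Theta(0)]_1\le C$. The term containing $W$ adds at most $R^{-1}$ to $\mathfrak e$. So Lemma 4.2 applies with $\beta=1$.

At the start of Phase II we then have $[\Theta(s_2)]_{1-\alpha/2}\le C$. The discarded term satisfies $\|\chi r(s_2)\|_\Gamma\le e^{-(s_2-s_1)/4}\le\lambda^{-1/4}$. Hence $\mathfrak e\le2\lambda^{-1/4}$. By the choice of $\eta$, the lemma applies again with $\beta=1-\frac\alpha2$.

**(a)** The flow fixes the origin and is $\lambda^C$-bi-Lipschitz. The quantities $K$, $\ell_1/\ell$ and $\ell_2/\ell$ lie in $[\lambda^{-C},\lambda^C]$. Thus (a) holds if $C_1$ is large in terms of $M$.

**(b)** The integral in (b) equals $-\int_0^s\Psi_{XY}(s',0,0)\,ds'$. By Lemma 4.2, we may replace $\Psi$ by $\varphi^a$ with an error $o(1)$ as $L\to\infty$. Let $\mathsf g=\Theta_*'(0)+r_Y(s,0,0)$. Differentiating (3.3) in $Y$ at the origin gives
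$$\partial_s\log\mathsf g=2\alpha A'+\varphi_{XY}(s,0,0)+O(C_q\nu).$$
By (3.5), $\log\mathsf g$ varies by less than $\frac12$. So (b) holds with $\hat S(t)=2\alpha A(s(t))$ and $c_0=\alpha a\eta^2$. The stated properties of $\hat S$ follow from (4.3).

**(c)** By (4.3), such a time belongs to Phase II. There $H=1$, $\delta\le P$ and $\|\varrho\|_{C^{1-\alpha}}\le P^{-4}$. Hence $\Theta$ has bounded $C^\beta$ seminorm in the isotropic variables $(X/\delta,Y)$. Therefore
$$[\rho]_\beta\le CK\ell_2^{\gamma-\beta}\le\lambda^{-\gamma\eta/2}e^{C\sqrt L}\ell^{\gamma-\beta}\le\lambda^{-\gamma\eta/3}\ell^{\gamma-\beta}.\qquad\square$$

## 5. Proof of Theorem 1.3

Set
$$L_n=(1+c_0)^nL_0,\qquad\lambda_n=e^{L_n},\qquad\ell_n=\lambda_n^{-B},\qquad\kappa=\frac{\gamma\eta}{6B}.$$
Here $B$ is large in terms of $\alpha$, and $L_0$ is large in terms of $\alpha$ and $d$. Let $\rho_n^*$ be the datum of Proposition 4.1 with parameters $(L_n,\ell_n)$.

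For $j>n$ we have $\ell_j/\ell_n\le\lambda_j^{-Bc_0/2}$. So the supports are disjoint, and the series converges uniformly. Moreover $\rho^*(0)=0$, while
$$\ell_n^{\kappa-\gamma}\rho^*(0,\ell_n)=\lambda_n^{\gamma(1-\eta)-B\kappa}\to\infty .$$
This proves part 1.

Write the local solution of (1.2) as $\rho=\sum_{n\le N}\rho_n$, where $\rho_n$ is the transport of $\rho_n^*$. Suppose that on $[0,t_*]$ every $\rho_n$ satisfies conclusion (a) with $2C_1$ in place of $C_1$. We show that all conclusions of Proposition 4.1 then hold. By continuity, they hold on $[0,1]$.

A symmetric field has a diagonal, trace-free gradient at the origin. Define
$$\Sigma_n(t)=\int_0^t\partial_2\Big(w+\sum_{j<n}\mathcal S\rho_j\Big)_2(t',0)\,dt' .$$
Then $\rho_n$ solves the equation of Proposition 4.1 with remainder
$$\Big(w+\sum_{j<n}\mathcal S\rho_j-\dot\Sigma_n(-x_1,x_2)\Big)+\sum_{j>n}\mathcal S\rho_j .$$

We estimate this field on the annulus $\frac12\ell_n\lambda_n^{-2C_1}\le|x|\le2\ell_n\lambda_n^{2C_1}$. In what follows, $C$ is independent of $B$.

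- For $j<n$, we have $[\nabla\mathcal S\rho_j]_\alpha\lesssim[\rho_j]_{1-\alpha}\le\lambda_j^C\ell_j^{-\alpha}$.
- For $j>n$, the stream function $\psi_j$ of $\mathcal S\rho_j$ satisfies $|\nabla^i\psi_j|\lesssim\|\rho_j\|_1|x|^{-\gamma-i}$ on the annulus, and $\|\rho_j\|_1\le\lambda_j^C\ell_j^{2+\gamma}$.

Cut off the stream function of the remainder to this annulus, leaving it unchanged near $\operatorname{supp}\rho_n$. We obtain a symmetric field $\mathsf w_n$ with
$$\int_0^{t_*}\|\nabla\mathsf w_n\|_\infty\le\lambda_n^C\ell_n^\alpha\Big(1+\sum_{j<n}\ell_j^{-\alpha}\Big)+\sum_{j>n}\lambda_j^C(\ell_j/\ell_n)^{2+\gamma}\le\lambda_n^{-C_1},$$
provided $B$ is large.

We check the other conditions in (4.1) by induction on $n$. Put $S_0=0$ and $S_{n+1}=S_n+\hat S_n$. For large $L_0$, conclusion (b) gives
$$|\Sigma_n-S_n|\le n+1\le\sqrt{L_n},\qquad S_n\le\sum_{j<n}c_0L_j=L_n-L_0,$$
and
$$0\le\dot S_{n+1}\le\lambda_n^{4\eta^2}\big(1+e^{9\sqrt{L_n}}\big)\le\lambda_{n+1}^{4\eta^2}.$$
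This completes the continuity argument.

Conclusion (a) gives the support and Lipschitz bounds. For large $B$ and $L_0$ it also gives
$$\|\rho(t)\|_{C^{\gamma-\kappa_1}}\le\sum_n\lambda_n^C\ell_n^{\kappa_1}\le d .$$

Finally, fix $t_0>0$. For $t\ge t_0$, we have $\hat S_j(t)=c_0L_j$ for all $j\ge j_0(t_0)$. Thus
$$S_n(t)\ge L_n-L_{j_0}\ge(1-\tfrac\eta2)L_n\qquad\text{for all }n\ge n_0(t_0).$$
For these $n$, conclusion (c) gives $[\rho_n(t)]_{\gamma+\kappa}\le\lambda_n^{-\gamma\eta/6}$, which is summable. The first $n_0$ layers are controlled by (a). $\square$

## 6. Finite Prandtl number and the proof of Theorem 1.2

### 6.1. Solutions with finitely many layers

Fix $N$. Given an admissible drift $w$, solve (1.2) with the drift $-w(1-t)$ and put $\theta(t)=-\rho(1-t)$. Then
$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\mathcal S\theta+w,\qquad\theta(1)=-\sum_{n\le N}\rho_n^* .$$
For $\varepsilon=0$ take $w=0$. For $\varepsilon>0$ we find $w$ as a fixed point. Constants may now depend on $\varepsilon$.

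Let $d_0\le1$. Let $\mathcal K$ be the set of continuous symmetric fields with
$$\sup_t\|w\|_{C^{1-\kappa_1}}+\int_0^1\|w\|_{C^{1,\alpha}}\,dt\le d_0 .$$
This set is convex, and it is closed under locally uniform convergence. For $w\in\mathcal K$, solve the linear problem
$$\varepsilon(\partial_tU+u\cdot\nabla U)+\Lambda^{2\alpha}U+\nabla\Pi=\theta e_2,\qquad\operatorname{div}U=0,\qquad U(0)=0,$$
and set $w'=U-\mathcal S\theta$. The energy estimate gives $\|U\|_2\le Cd$. Each dyadic block of $w'$ satisfies
$$\varepsilon(\partial_t+u\cdot\nabla)\Delta_jw'+\Lambda^{2\alpha}\Delta_jw'=\varepsilon[\Delta_j\mathcal S,u\cdot\nabla]\theta-\varepsilon[\Delta_j\mathbb P,u\cdot\nabla]U .$$

Let $\mathcal M=\sup_t\|U\|_{C^{1-\kappa_1}}$. It is finite by the linear estimates (2.2) and (2.3), since $\nabla u\in L^1L^\infty$. Theorem 1.3 gives $\|u\|_{C^{1-\kappa_1}}\le Cd+d_0$. So (2.1) and (2.3) yield, for $j\ge0$,
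$$\|\Delta_jw'(t)\|_\infty\le e^{-c2^{2\alpha j}t}\|\Delta_j\mathcal S\theta(0)\|_\infty+C2^{-j(1+2\alpha-2\kappa_1)}(d+d_0)(d+\mathcal M). \tag{6.1}$$
It follows that $\mathcal M\le Cd+C(d+d_0)(d+\mathcal M)$. Hence $\mathcal M\le Cd$ if $d\le d_0$ and $d_0$ is small.

Since $2\kappa_1<\alpha$, integrating (6.1) in time also gives $\int_0^1\|w'\|_{C^{1,\alpha}}dt\le Cd$. Thus $w'\in\mathcal K$ when $d\ll d_0$. These choices do not depend on $N$.

The image of $\mathcal K$ is relatively compact. Indeed, the spatial Hölder norms are bounded, and the equations bound the time derivatives in a negative norm.

The map $w\mapsto w'$ is also continuous. If $w_m\to w$, any subsequential limit of the corresponding $\theta_m$ is a Lipschitz solution with drift $w$, and is therefore unique. The limit of $U_m$ is then the unique $L^2$ solution of the linear problem.

The Schauder–Tychonoff theorem gives a fixed point. At this point $U=u$. We have obtained a solution $(\theta^N,u^N)$ of (B$_\alpha$) on $[0,1]$ with $u^N(0)=0$.

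### 6.2. Passage to the limit

The temperatures $\theta^N$ are supported in $B_1$ and bounded in $L^\infty(0,1;C^{\gamma-\kappa_1})$. The velocities $u^N$ are bounded in $L^\infty(0,1;L^2\cap C^{1-\kappa_1})$. By Theorem 1.3 and (6.1), the pairs are also bounded in the class (1.1) for each $T<1$.

A subsequence converges locally uniformly on $[0,1]\times\mathbb R^2$ to a solution $(\theta,u)$ with the same bounds. Its datum $\theta_0=\theta(0)$ lies in $C^{\gamma+\kappa}$ and has compact support. If $\varepsilon>0$, then $u(0)=0$. By Proposition 1.1, this is the unique solution with these data.

As $t\to1$, the temperature converges uniformly to $-\rho^*\notin C^{\gamma-\kappa}$. Lower semicontinuity gives $\|\theta(t)\|_{C^{\gamma-\kappa}}\to\infty$.

Suppose finally that $\int_0^1\|\operatorname{curl}u\|_\infty dt<\infty$. Then $u$ is log-Lipschitz with a constant that is integrable in time. The inverse flows from $t$ back to $t_0$ are uniformly Hölder for $t_0<t<1$, with an exponent that tends to $1$ as $t_0\to1$. Since $\theta(t_0)\in C^{\gamma+\kappa}$, the temperature would stay bounded in $C^\gamma$. This is a contradiction, and Theorem 1.2 is proved. $\square$

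## References

1. L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*, preprint (2026).
2. R. Caflisch, O. Orellana, *Singular solutions and ill-posedness for the evolution of vortex sheets*, SIAM J. Math. Anal. 20 (1989).
3. Á. Castro, D. Córdoba, C. Fefferman, F. Gancedo, *Breakdown of smoothness for the Muskat problem*, Arch. Ration. Mech. Anal. 208 (2013).
4. D. Chae, *Global regularity for the 2D Boussinesq equations with partial viscosity terms*, Adv. Math. 203 (2006).
5. J. Chen, T. Y. Hou, *Finite time blowup of 2D Boussinesq and 3D Euler equations with $C^{1,\alpha}$ velocity and boundary*, Comm. Math. Phys. 383 (2021).
6. D. Cobb, *On the well-posedness of a fractional Stokes-transport system*, arXiv:2301.10511.
7. P. Constantin, W. E, E. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).
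8. D. Córdoba, L. Martínez-Zoroa, F. Zheng, *Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\mathbb R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$*, Ann. PDE 11 (2025).
9. D. Córdoba, L. Martínez-Zoroa, F. Zheng, *Finite time blow-up for the hypodissipative Navier Stokes equations with a force in $L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$*, Arch. Ration. Mech. Anal. 250 (2026).
10. M. Dai, *Finite-time blowup for 2D unforced IPM*, arXiv:2610.06712.
11. J. Duchon, R. Robert, *Global vortex sheet solutions of Euler equations in the plane*, J. Differential Equations 73 (1988).
12. T. Elgindi, *On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation*, Arch. Ration. Mech. Anal. 225 (2017).
13. T. Elgindi, *Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$*, Ann. of Math. 194 (2021).
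14. T. Elgindi, F. Pasqualotto, *From instability to singularity formation in incompressible fluids*, arXiv:2310.19780.
15. T. Hmidi, S. Keraani, F. Rousset, *Global well-posedness for a Boussinesq–Navier–Stokes system with critical dissipation*, J. Differential Equations 249 (2010).
16. T. Y. Hou, C. Li, *Global well-posedness of the viscous Boussinesq equations*, Discrete Contin. Dyn. Syst. 12 (2005).
17. C. Khor, X. Xu, *Temperature patches for the subcritical Boussinesq–Navier–Stokes system with no diffusion*, arXiv:2007.14578.
18. A. Kiselev, J. Park, Y. Yao, *Small scale formation for the 2-dimensional Boussinesq equation*, Anal. PDE 18 (2025).
19. O. Lazar, L. Xue, J. Yang, *Global regularity and infinite Prandtl-number limit for 2D Boussinesq temperature patches in $W^{k,\infty}$ and $C^{k,\gamma}$: lower-order case*, arXiv:2610.12253.
20. OpenAI, *Finite time blowup for the Euler equation*, preprint (2026).
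21. A. Stefanov, J. Wu, X. Xu, Z. Ye, *Global regularity of the 2D fractional Boussinesq equations with subcritical dissipation*, arXiv:2606.03680.
22. H. Wang, Z. Zhang, *A frequency localized maximum principle applied to the 2D quasi-geostrophic equation*, Comm. Math. Phys. 301 (2011).
23. F. Zheng, *Finite-time blowup of the IPM equation from smooth initial data without forcing*, arXiv:2610.06544.
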